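\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\PP{\mathbb P}
\def\E{\mathbb E}
\def\M{\mathcal M}
\def\cP{\mathcal P}
\def\cC{\mathcal C}
\def\cA{\mathcal A}
\def\cJ{\mathcal J}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\eps{\varepsilon}
\def\inv{^{-1}}
\def\SO{\operatorname{SO}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\Gr{\operatorname{Gr}}
\def\Hom{\operatorname{Hom}}
\def\Prob{\operatorname{Prob}}
\def\Leb{\operatorname{Leb}}
\def\Op{\operatorname{Op}}
\def\Id{\operatorname{Id}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\supp{\operatorname{supp}}
\def\Lr{\Lambda_{\operatorname{r}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Measure classification in infinite volume]{On measure classification for semisimple group actions on infinite volume homogeneous spaces}
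\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Ratner's measure classification for a semisimple group $H$ acting on $\Gamma\backslash G$ to infinite and to quasi-invariant measures, for an arbitrary discrete subgroup $\Gamma$, when $H$ acts irreducibly on $\mathfrak g/\mathfrak h$. An ergodic measure with no projective factor lies on one orbit or is absolutely continuous. Under a nondegeneracy condition on radial limit points, we classify the locally finite diagonally invariant measures on any product of two rank one quotients, and the locally finite invariant measures on geodesic planes of any dimension in any hyperbolic manifold.

We also prove that every non-atomic singular measure on a manifold of dimension at least two carries a field of probability measures on tangent subspaces that is preserved by all of its $C^1$ symmetries.
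\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ratner's work on joinings of horocycle flows \cite{ratner83} led to her classification of the finite ergodic measures on $\Gamma\backslash G$ for subgroups generated by unipotent elements \cite{ratner91}. When $\Gamma$ has infinite covolume, most of the natural invariant measures are infinite, and her theorem does not apply to them.

Much is known for horospherical subgroups. Their locally finite invariant measures are classified in \cite{burger,roblin,winter} for geometrically finite groups, and in \cite{CK} in higher rank settings. Joinings of Burger--Roblin measures were classified by Mohammadi and Oh \cite{MO} in dimensions two and three, and by Warren \cite{warren} in all dimensions, for convex cocompact and certain geometrically finite groups.

For semisimple acting groups, the known results place strong conditions on $\Gamma$. The theorem of Benoist and Quint \cite{BQ} treats the diagonal action on $\Gamma_1\backslash G_0\times\Gamma_2\backslash G_0$ when $\Gamma_1$ is a cocompact lattice; see \cite[Theorem 1.1]{MO2}. For convex cocompact hyperbolic manifolds with Fuchsian ends, closures of geodesic planes were classified by McMullen, Mohammadi and Oh \cite{MMO} and by Lee and Oh \cite{LO}. For the same manifolds, Miller \cite{miller} has recently classified the locally finite $\SO(k,1)^\circ$-invariant measures on frames whose plane meets the interior of the convex core. His proof applies Ratner's theorem on the compact totally geodesic boundary of the core.

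Our aim is a classification that makes no assumption on $\Gamma$. In what follows,
\begin{center}
$G$ is a connected Lie group, $\Gamma<G$ is any discrete subgroup, and\\
$H<G$ is closed, connected and semisimple, without compact factors.
\end{center}
The group $H$ acts on $X:=\Gamma\backslash G$ from the right.

Some condition on the measure is needed, because flexible actions of smaller groups can be induced up to $H$. For example, let $\Gamma<\SO(3,1)^\circ$ preserve a plane $\HH^2\subset\HH^3$ and act cocompactly on it. Every geodesic of $\HH^2$ lies in a unique plane orthogonal to $\HH^2$, so every geodesic current gives a locally finite $\SO(2,1)^\circ$-invariant measure on $X$; compare \cite{MMO}. The next definition singles out the induced measures.

\begin{definition}
Let $\mu$ be an ergodic $H$-quasi-invariant measure on $X$. A \emph{projective factor} of $\mu$ is a measurable map $\phi:X\to\PP(W)$, where $W$ is a nontrivial irreducible finite dimensional real representation of $H$, such that $\phi(xh)=h\inv\phi(x)$ on an invariant conull set.
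\end{definition}

\begin{theorem}\label{thm:main}
Suppose that $H$ acts irreducibly and nontrivially on $\mathfrak g/\mathfrak h$. Let $\mu$ be a $\sigma$-finite ergodic $H$-quasi-invariant measure on $X$ with no projective factor. Then $\mu$ is carried by a single $H$-orbit or is absolutely continuous with respect to Haar measure.

If in addition $\mu$ is locally finite and $H$-invariant, then it is
\begin{itemize}
\item an invariant measure on a closed $H$-orbit, or
\item the restriction of a Haar measure to an $H$-invariant Borel set.
\end{itemize}
\end{theorem}

The hypothesis on $H$ holds for the diagonal $\Delta(G_0)<G_0\times G_0$ with $G_0$ simple and noncompact, for noncompact real forms of complex simple groups, for $\SO(p,q)^\circ<\SL_{p+q}(\R)$ with $p\ge2$ and $q\ge1$, and for $\SL_d(\R)<\SL_d(\R)\ltimes\R^d$. A finite invariant measure has no projective factor, by Poincar\'e recurrence. The restriction to a subset is unavoidable, since Haar measure is often not ergodic in infinite volume.

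In rank one, the condition on $\mu$ can be checked on the limit set.

\begin{definition}\label{def:radial}
Let $H$ be simple of real rank one with finite center, and let $Y=H/K$ be its symmetric space, with base point $o$. For $x\in X$ and a compact $K$-invariant set $\Omega\subseteq X$, put $\Omega_x=\{ho:xh\in\Omega\}$. Let $\Lr(x)\subseteq\partial Y$ consist of the endpoints of the rays that meet some $\Omega_x$ in an unbounded set. A measure on $X$ is \emph{nondegenerate} if, for almost every $x$, the set $\Lr(x)$ is not contained in the boundary of a proper totally geodesic subspace of $Y$.
\end{definition}

If $Y=\HH^2$, this only asks that $\Lr(x)$ have at least three points. In the example above it has exactly two. We prove that nondegenerate locally finite ergodic invariant measures have no projective factors (Theorem \ref{thm:criterion}). This gives a classification of joinings for the diagonal action, with no hypothesis on the groups or on the marginals.

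\begin{theorem}\label{thm:joinings}
Let $G_0$ be a connected simple Lie group of real rank one with finite center, and let $\Gamma_1,\Gamma_2<G_0$ be discrete. Every nondegenerate locally finite ergodic $\Delta(G_0)$-invariant measure on $\Gamma_1\backslash G_0\times\Gamma_2\backslash G_0$ is
\begin{itemize}
\item an invariant measure on a closed orbit $[(g_0,1)]\Delta(G_0)$, where $g_0\inv\Gamma_1g_0\cap\Gamma_2$ is Zariski dense, or
\item the restriction of a product of Haar measures to an invariant Borel set.
\end{itemize}
\end{theorem}

Write $\Lambda(\Gamma_i)$ and $\Lr(\Gamma_i)$ for the usual limit set and radial limit set. If $\Gamma_1$ is convex cocompact, then $\Lr(\Gamma_1g_1,\Gamma_2g_2)=g_1\inv\Lambda(\Gamma_1)\cap g_2\inv\Lr(\Gamma_2)$. In particular, nondegeneracy is automatic if $\Gamma_1$ is cocompact and $\Gamma_2$ is Zariski dense, which is the case due to Benoist and Quint.

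For real hyperbolic manifolds we can also remove the irreducibility hypothesis. Let $\cC_k$ be the space of \emph{$k$-planes}, that is, totally geodesic copies of $\HH^k$ in $\HH^n$. For a plane $R$ of dimension at least $k$, let $\cC_k(R)$ be the set of $k$-planes in $R$, and let $m_R$ be its isometry invariant measure.

\begin{theorem}\label{thm:planes}
Let $2\le k<n$, let $\Gamma<\SO(n,1)^\circ$ be discrete, and let $\nu$ be a locally finite ergodic $\Gamma$-invariant measure on $\cC_k$. Suppose that for $\nu$-a.e.\ $S$, the set $\partial S\cap\Lr(\Gamma)$ lies in no smaller sphere than $\partial S$. Then there is a plane $R$ with $k\le\dim R\le n$ such that $\nu$ is carried by $\Gamma\,\cC_k(R)$, and on $\cC_k(R)$ it is a multiple of the restriction of $m_R$ to a Borel set.
\end{theorem}

The theorem also gives information whenever $\partial S$ almost surely contains three radial limit points. Replacing $S$ by the plane that its radial limit points span gives a locally finite measure to which the theorem applies. For manifolds with Fuchsian ends, \cite{miller} gives finer conclusions: it treats frames, identifies the Borel set, and shows that $R$ is properly immersed. We do not prove these refinements for general $\Gamma$. We also leave open the extension of Theorem \ref{thm:main} to all reducible $\mathfrak g/\mathfrak h$.

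The source of these results is a statement about arbitrary measures. Let $\nu$ be a measure on a manifold $Z$. A \emph{symmetry} of $\nu$ is a pair $(\gamma,E)$, where $\gamma$ is a $C^1$ diffeomorphism between open subsets of $Z$ and $E$ is a Borel subset of its domain with $\gamma_*(\nu|_E)\ll\nu$. Let $\Gr(W)$ denote the compact space of linear subspaces of $W$ other than $0$ and $W$.

\begin{theorem}\label{thm:singular}
Let $Z$ be a second countable $C^1$ manifold of dimension $d\ge2$. Let $\nu$ be a $\sigma$-finite measure on $Z$ that has no atoms and is singular with respect to Lebesgue measure. Then there is a Borel family of probability measures $\kappa_z$ on $\Gr(T_zZ)$ such that every symmetry $(\gamma,E)$ of $\nu$ satisfies
\[\kappa_{\gamma z}=(D_z\gamma)_*\kappa_z\quad\text{for $\nu$-a.e. }z\in E.\]
\end{theorem}

Dichotomies between atomic and absolutely continuous measures are known for stationary or invariant probability measures of random diffeomorphisms. See the work of Brown and Rodriguez Hertz \cite{BRH} on surfaces, and \cite{BEFRH,BEFRH2,BZ} in higher dimensions. Theorem \ref{thm:singular} involves only a measure class, which is why it applies in infinite volume.

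To prove it, we magnify $\nu$ at a typical point and obtain a scale invariant random measure, as in Hochman's theory of fractal distributions \cite{hochman}; see also \cite{MP}. The main observation is that the information which this random measure transmits through Gaussian noise is a \emph{geodesically convex} function of the shape of the noise. The derivative formulas behind this are those of \cite{GSV,PP}. As in \cite{AB}, a convex function determines a geometric structure unless it is very degenerate, and we show that in the degenerate case the magnified measures are flat. Dimension zero is then treated through directions between nearby points, an idea that also appears in \cite{ioana,miller}. Full dimension is treated through the microlocal defect measure \cite{tartar} of the square root of the mollified density, in the spirit of the high frequency estimates of \cite{DD}. For Theorem \ref{thm:planes} we add a drift argument modelled on \cite{BQ}, which flatness makes short.

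The sections are arranged as follows. In \S\ref{sec:prelim}, we construct the random magnifications. In \S\ref{sec:singular}, we prove Theorem \ref{thm:singular}. In \S\ref{sec:factors}, we exclude projective factors in rank one by mass transport, in the manner of \cite{adams,BLPS}. Theorems \ref{thm:main} and \ref{thm:joinings} are deduced in \S\ref{sec:joinings}, and Theorem \ref{thm:planes} is proved in \S\ref{sec:planes}.

\section{Preliminaries and notation}\label{sec:prelim}

We use the following notation.
\begin{itemize}
\item $g\tau$ and $\tau+v$ are the images of a measure $\tau$ on $\R^d$ under $g\in\GL_d(\R)$ and under translation by $v$.
\item $\Leb_V$ is Lebesgue measure on a linear subspace $V$, with $\Leb_0=\delta_0$. These measures are called \emph{flat}.
\item $B(x,r)$ is a closed ball, and $\zeta$ is a standard Gaussian vector in $\R^d$.
\item $\cP$ is the symmetric space of positive definite matrices of determinant one. An element $g\in\GL_d(\R)$ acts on it by the isometry $Q\mapsto|\det g|^{2/d}(g\inv)^TQg\inv$.
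\end{itemize}

\subsection{Natural families}

A measurable family of objects on the tangent spaces $T_zZ$, defined $\nu$-a.e., is \emph{natural} if it is equivariant under every symmetry of $\nu$, as in Theorem \ref{thm:singular}.

Cut $Z$ into countably many Borel sets that lie in charts, map these charts onto disjoint open subsets of the unit ball, and replace $\nu$ by an equivalent probability measure. Each symmetry splits into countably many symmetries of the new measure. So in constructing natural families we may assume, as we do until the end of \S\ref{sec:singular}, that $\nu$ is a compactly supported probability measure on $\R^d$.

\begin{lemma}\label{lem:limit}
Let $F$ be a Polish space with a continuous action of $\GL_d(\R)$. Let $\kappa^m_x\in\Prob(F)$ be Borel families such that the measures $\int\kappa_x^m\,d\nu(x)$ are tight. Along a subsequence, there is a Borel family $\kappa_x\in\Prob(F)$ with
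\[\int\kappa^m_x(f_x)\,d\nu(x)\to\int\kappa_x(f_x)\,d\nu(x)\]
for every jointly measurable family $f_x\in C_b(F)$ with $\int\|f_x\|_\infty d\nu<\infty$.

Suppose that $(\gamma,E)$ is a symmetry and that $\kappa^m_{\gamma x}(f)-\kappa^m_x(f\circ D_x\gamma)\to0$ in measure on $E$ for each $f\in C_b(F)$. Then $\kappa$ is equivariant under $(\gamma,E)$.
\end{lemma}

\begin{proof}
The first part is Prokhorov's theorem for Young measures. One disintegrates a weak limit on $\R^d\times F$ and applies Lusin's theorem to $x\mapsto f_x|_{F_0}$, for large compact $F_0\subseteq F$. For the second part, integrate over a Borel set $E'\subseteq E$. Both terms converge by the first part, because $\gamma_*(\nu|_{E'})$ has a density in $L^1(\nu)$.
\end{proof}

\subsection{Sceneries}

Let $\M$ be the space of nonzero measures $\tau$ on $\R^d$, up to positive scalars, that integrate $e^{-c|w|^2}$ for all $c>0$. Normalize by $\tau(e^{-|w|^2})=1$, and give $\M$ the topology of weak convergence of all the finite measures $e^{-|w|^2/j}\tau$, $j\in\mathbb N$. Then $\M$ is Polish, the affine group acts continuously on it, and the sets $\{\tau:\tau(e^{-|w|^2/j})\le C_j\text{ for all }j\}$ are compact. Let
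\[\tau_{x,s}=\tau^\nu_{x,s}\in\M\]
be the image of $\nu$ under $y\mapsto e^s(y-x)$.

\begin{lemma}\label{lem:basic}
For all $c,r>0$ and $y\in\R^d$,
\[\int\frac{e^{-c|y-x|^2/r^2}}{\nu(B(x,r))}\,d\nu(x)\le C(c,d).\]
Consequently, if $x$ has law $\nu$, the laws of $\tau_{x,s}$ for $s\ge0$ are tight.
\end{lemma}

\begin{proof}
Tile $\R^d$ by cubes of diameter $r$. A cube is contained in $B(x,r)$ for each of its points $x$, so it contributes at most the supremum of the numerator on that cube. The sum of these suprema is bounded. Integrating in $y$ bounds the mean of $\tau_{x,s}(e^{-c|w|^2})$ uniformly in $s$, which gives tightness.
\end{proof}

\begin{lemma}\label{lem:chart}
Let $\nu'$ be another compactly supported finite measure, and let $\gamma$ be a $C^1$ diffeomorphism between open sets with $\gamma_*(\nu|_E)\ll\nu'$. Then, as $s\to\infty$, the distance between $\tau^{\nu'}_{\gamma x,s}$ and $D_x\gamma\,\tau^\nu_{x,s}$ tends to zero in measure on $E$.
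\end{lemma}

\begin{proof}
First let $h\in L^1(\nu)$ and $c>0$. We claim that
\begin{equation}\label{eq:density}
\frac1{\nu(B(x,r))}\int|h(y)-h(x)|\,e^{-c|y-x|^2/r^2}d\nu(y)\to0
\end{equation}
in measure as $r\to0$. If $h\in C_c(\R^d)$, then $|h(y)-h(x)|e^{-c|y-x|^2/2r^2}\to0$ uniformly, and Lemma \ref{lem:basic} applies with $c/2$. If $\|h\|_1$ is small, the same lemma shows that the contributions of $|h(y)|$ and of $|h(x)|$ are small in measure, uniformly in $r$. This proves the claim. Hence $\tau^{\lambda}_{x,s}$ and $\tau^\nu_{x,s}$ are asymptotic in $\lambda$-measure for every finite $\lambda\ll\nu$.

We may assume that $E$ is compact, and by the previous paragraph that $\nu=\nu|_E$ and $\nu'=\gamma_*\nu$. Then $\tau^{\nu'}_{\gamma x,s}$ is the image of $\tau^\nu_{x,s}$ under
\[\gamma_{x,s}(w)=e^s\big(\gamma(x+e^{-s}w)-\gamma x\big).\]
We have $|\gamma_{x,s}(w)-D_x\gamma\,w|=o(1)|w|$, uniformly for $x\in E$ and bounded $w$. Since $\gamma$ is bi-Lipschitz on $E$, we also have $|\gamma_{x,s}(w)|\ge c|w|$ on the support. These two estimates and tightness prove the lemma.
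\end{proof}

Let $T_m\to\infty$. The \emph{scenery} of $\nu$ along $(T_m)$ is the limit $(P_x)$, in the sense of Lemma \ref{lem:limit}, of the families
\[\frac1{T_m}\int_0^{T_m}\delta_{\tau_{x,s}}\,ds\in\Prob(\M).\]
It exists after passing to a subsequence. By Lemma \ref{lem:chart}, it is natural, it is independent of the chart, and it is unchanged when $\nu$ is replaced by a measure $\lambda\ll\nu$. Thus sceneries make sense for measure classes on manifolds.

\begin{lemma}\label{lem:zero}
Suppose that $\nu$ has no atoms. Then there is a natural family of measures on $\PP(\R^d)$ whose total mass at $x$ is $P_x(\{\delta_0\})$.
\end{lemma}

\begin{proof}
Define $\hat\M$ in the same way as $\M$, using measures on $\R^d\times\PP(\R^d)$. Let $\hat\tau_{x,s}\in\hat\M$ be the image of $\nu$ under $y\mapsto(e^s(y-x),[y-x])$. The proofs of Lemmas \ref{lem:basic} and \ref{lem:chart} apply to $\hat\tau_{x,s}$, because \eqref{eq:density} is an estimate in total variation and the estimate on $\gamma_{x,s}$ controls directions. Along a subsequence we obtain a natural family $\hat P_x\in\Prob(\hat\M)$ that projects to $P_x$. An element of $\hat\M$ lying over $\delta_0$ is a probability measure on $\PP(\R^d)$. Integrate these measures against $\hat P_x$.
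\end{proof}

For $\sigma\in\M$, let $\pi_\sigma$ be the probability measure proportional to $e^{-|w|^2/2}d\sigma(w)$.

\begin{definition}\label{def:palm}
We call $P\in\Prob(\M)$ a \emph{Palm distribution} if it is invariant under the dilations $\tau\mapsto e^s\tau$ and has the following property for every $g\in\GL_d(\R)$. If $\tau$ has law $P$ and is independent of $\zeta$, then the conditional law of $\zeta$ given $\sigma=g\tau+\zeta$ is $\pi_\sigma$.
\end{definition}

In particular, $0\in\supp\tau$ almost surely.

\begin{lemma}\label{lem:palm}
For $\nu$-a.e.\ $x$, $P_x$ is a Palm distribution.
\end{lemma}

\begin{proof}
Dilation invariance follows from the averaging in $s$. Let $x$ have law $\nu$ and put $y=x-e^{-s}g\inv\zeta$. Then $\sigma=g\tau_{x,s}+\zeta=g\tau_{y,s}$, and by Bayes' formula the law of $\zeta=e^sg(x-y)$ given $y$ is $\pi_\sigma$. So for $\chi\in C_c(\R^d)$ and $f\in C_b(\M\times\R^d)$,
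\[\E\Big[\chi(y)\Big(f(\sigma,\zeta)-\int f(\sigma,w)\,d\pi_\sigma(w)\Big)\Big]=0.\]
Replacing $\chi(y)$ by $\chi(x)$ changes this by $o(1)$ as $s\to\infty$. The mean over $\zeta$ of the expression in round brackets is a bounded continuous function of $g$ and $\tau_{x,s}$. Hence its $P_x$-integral vanishes for a.e.\ $x$. Now use a countable determining set of functions $f$ and a countable dense set of elements $g$.
\end{proof}

\section{Rigidity of singular measures}\label{sec:singular}

This section contains the proof of Theorem \ref{thm:singular}. In \S\ref{sec:convex} we attach a convex function to each Palm distribution. In \S\ref{sec:flat} we use it to produce a natural family on $\Gr(\R^d)$ unless the scenery is Lebesgue measure on $\R^d$. That last case is treated in \S\ref{sec:full}.

\subsection{Convexity of the information}\label{sec:convex}

For $\tau\in\M$, $\xi\in\R^d$ and a positive definite matrix $Q$, put
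\[\Psi_\tau(\xi,Q)=\log\int e^{\xi\cdot w-\frac12w\cdot Qw}\,d\tau(w),\qquad b=\nabla_\xi\Psi_\tau,\qquad M=\nabla_\xi^2\Psi_\tau.\]
Thus $b$ and $M$ are the mean and covariance of the probability measure proportional to the integrand. Let
\[I_\tau(Q)=-\E\,\Psi_\tau(\xi,Q),\]
where $\xi$ is a centered Gaussian vector with covariance $Q$.

\begin{proposition}\label{prop:convex}
Let $P$ be a Palm distribution. Then
\[\Phi_P(Q)=\int\big(I_\tau(Q)-I_\tau(\Id)\big)\,dP(\tau)\]
is a convex $C^2$ function on $\cP$ with bounded gradient, and $\Phi_{gP}\circ g-\Phi_P$ is constant for each $g\in\GL_d(\R)$. For symmetric $D$,
\begin{equation}\label{eq:hess}
\frac{d^2}{dt^2}\Big|_{t=0}\Phi_P(e^{tD})=\frac14\,\E\,\|MD-DM\|_{\mathrm{HS}}^2,
\end{equation}
where $M$ is evaluated at $Q=\Id$ and the mean is over both $\tau$ and $\xi$.
\end{proposition}

\begin{proof}
Fix $\tau$. The region $|w|\ge C(1+|\xi|)$ contributes a bounded amount to each moment of the normalized integrand. So $\Psi_\tau$ and its derivatives grow at most polynomially in $\xi$, locally uniformly in $Q$. Write $\partial_B$ for the derivative in $Q$ along a symmetric matrix $B$. For functions $f(\xi,Q)$ with this growth, the heat equation gives
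\[\partial_B\,\E f=\E\,\cL_Bf,\qquad\text{where }\cL_B=\partial_B+\tfrac12\textstyle\sum B_{ij}\partial_{\xi_i}\partial_{\xi_j}.\]
From $\cL_Be^{\Psi_\tau}=0$ we get $\cL_B\Psi_\tau=-\frac12b\cdot Bb$. Differentiating in $\xi$ gives $\cL_Bb=-MBb$. Therefore
\begin{align*}
\partial_BI_\tau&=\tfrac12\E[b\cdot Bb],\\
\partial_{B'}\partial_BI_\tau&=\tfrac12\E\big[\tr(BMB'M)-2\,b\cdot BMB'b\big].
\end{align*}

Now let $\tau$ have law $P$. At $Q=\Id$, take $\xi=-\zeta$ and $\sigma=\tau+\zeta$. By Definition \ref{def:palm},
\[b=\E[\zeta\mid\sigma]-\zeta\quad\text{and}\quad M=\E[bb^T\mid\sigma].\]
In particular, each moment of $b$ and $M$ is bounded independently of $P$. Since $\Psi_\tau(g^T\xi,g^TQg)=\Psi_{g\tau}(\xi,Q)$ and $gP$ is a Palm distribution, such bounds hold locally uniformly in $Q$. The first two derivatives of $I_\tau$ are thus locally uniformly integrable. So $\Phi=\Phi_P$ is well defined and $C^2$ on the cone of positive definite matrices, and at $\Id$,
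\begin{equation}\label{eq:deriv}
\partial_B\Phi=\tfrac12\E\tr(BM),\qquad\partial_{B'}\partial_B\Phi=-\tfrac12\E\tr(BMB'M).
\end{equation}

We also have $\Phi_{gP}(Q)=\Phi(g^TQg)-\Phi(g^Tg)$. For scalar $g$, dilation invariance turns this into $\Phi(tQ)=\Phi(Q)+\Phi(t\Id)$. The asserted equivariance on $\cP$ follows, and with \eqref{eq:deriv} it bounds the gradient. Differentiating the last identity in $Q$ and then in $t$ gives $\partial_B\Phi+\partial_{\Id}\partial_B\Phi=0$ at $\Id$. By \eqref{eq:deriv}, this means that
\[\E M=\E M^2.\]
So the left side of \eqref{eq:hess} equals
\[\partial_{D^2}\Phi+\partial_D^2\Phi=\tfrac12\E\big[\tr(D^2M^2)-\tr(DMDM)\big],\]
which is the right side. Equivariance gives convexity at all other points.
\end{proof}

\subsection{Degenerate information implies flat sceneries}\label{sec:flat}

For a nonempty set $C\subseteq\cP$, let $\cA(C)$ be the algebra generated by the endomorphisms $Q\inv Q'$ with $Q,Q'\in C$. Let $\cJ(C)$ be the two-sided ideal of $\cA(C)$ generated by its commutators. Both depend equivariantly on $C$.

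\begin{lemma}\label{lem:flat}
Let $P$ be a Palm distribution. Suppose that $\Phi_P$ is constant on a convex set $C\subseteq\cP$, and that the subspace spanned by $\cJ(C)\R^d$ is $\R^d$. Then $P$ is carried by the flat measures.
\end{lemma}

\begin{proof}
We may assume that $\Id\in C$. Then $\cA(C)$ is generated by finitely many of the symmetric matrices in $C$. By \eqref{eq:hess} and continuity in $\xi$, for $P$-a.e.\ $\tau$ the matrix $M(\xi,\Id)$ commutes with these generators for all $\xi$.

Fix such a $\tau$. The symmetric trilinear form $\Theta=\nabla^3_\xi\Psi_\tau(\xi,\Id)$ satisfies $\Theta(Qu,v,w)=\Theta(u,Qv,w)$ for each generator $Q$. For two generators we get
\[\Theta(QQ'u,v,w)=\Theta(u,Qv,Q'w)=\Theta(Q'Qu,v,w).\]
The kernel of $\Theta$ is thus $\cA(C)$-invariant and contains the images of the commutators of the generators. So it contains $\cJ(C)\R^d$, and $\Theta=0$.

It follows that $\Psi_\tau(\cdot,\Id)$ is quadratic, so $\pi_\tau$ is a possibly degenerate Gaussian measure. As $0\in\supp\tau$, we have $\tau=e^q\Leb_V$, where $V$ is a linear subspace and $q$ is a polynomial of degree at most two. The dilates of $\tau$ therefore converge to $\Leb_V$ in $\M$. Since $P$ is dilation invariant and the flat measures form a compact set, $\tau$ is almost surely flat.
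\end{proof}

Fix a scenery $(P_x)$ of $\nu$, and write $\Phi_x=\Phi_{P_x}$. This function and its gradient are Borel in $x$. Up to additive constants, the family $(\Phi_x)$ is natural.

\begin{lemma}\label{lem:flow}
Let $Y_x\subseteq\cP$ be a Borel family of complete connected totally geodesic submanifolds. On the set of $x$ for which $\Phi_x|_{Y_x}$ has no minimum, there is a family of probability measures on the visual boundaries $\partial Y_x$ that is equivariant under every symmetry preserving $(Y_x)$.
\end{lemma}

\begin{proof}
Choose $q_x(0)\in Y_x$ measurably, and let $q_x(t)$ be its trajectory under the downward gradient flow of $\Phi_x|_{Y_x}$. A limit point of the trajectory would be a critical point, hence a minimum. So $q_x(t)$ leaves every compact set. By convexity, the flow does not increase distances. Thus, for a symmetry preserving $(Y_x)$, the points $q_{\gamma x}(t)$ and $D_x\gamma\,q_x(t)$ stay a bounded distance apart, and they are asymptotic in the visual compactification of $\cP$. Apply Lemma \ref{lem:limit} to the point masses at $q_x(m)$ in that compactification.
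\end{proof}

\begin{proposition}\label{prop:leb}
Suppose that $\nu$ has no atoms and that every natural family of finite measures on $\Gr(\R^d)$ vanishes almost everywhere. Then there is a sequence $s_m\to\infty$ such that $\tau_{x,s_m}\to\Leb_{\R^d}$ in measure.
\end{proposition}

\begin{proof}
The endpoint of a geodesic ray $(Q_t)$ in $\cP$ equivariantly determines the subspace $\{w:w\cdot Q_tw\to0\}\in\Gr(\R^d)$. So Lemma \ref{lem:flow}, with $Y_x=\cP$, shows that $\Phi_x$ attains its minimum for a.e.\ $x$. The set $C_x$ of minima is closed, convex and natural. It has a countable dense family of measurable selections, so $\cA(C_x)$ and $\cJ(C_x)$ are measurable.

In each of the following cases we obtain a natural probability measure on $\Gr(\R^d)$.
\begin{itemize}
\item If $C_x$ is one point $Q$, take the $\SO(Q)$-invariant measure on $\PP(\R^d)$.
\item If $C_x$ is not a point and $\cA(C_x)$ is commutative, then this algebra is diagonalizable and does not consist of scalars. Take the uniform measure on its joint eigenspaces.
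\item If $\cJ(C_x)\R^d$ spans a nonzero proper subspace, take the point mass at that subspace.
\end{itemize}
These cases therefore occur on a null set, and Lemma \ref{lem:flat} shows that $P_x$ is carried by flat measures. The restriction of $P_x$ to $\{\Leb_V:V\in\Gr(\R^d)\}$ is a natural family, so it vanishes. By Lemma \ref{lem:zero}, $P_x(\{\delta_0\})=0$. Thus $P_x$ is the point mass at $\Leb_{\R^d}$, and suitable $s_m\in[T_m/2,T_m]$ satisfy the conclusion.
\end{proof}

\subsection{Singular measures of full dimension}\label{sec:full}

\begin{proposition}\label{prop:full}
Suppose that $\nu$ is singular and that $\tau_{x,s_m}\to\Leb_{\R^d}$ in measure, where $s_m\to\infty$. Then there is a natural family of probability measures on the space $\mathcal H$ of linear hyperplanes in $\R^d$.
\end{proposition}

We keep these hypotheses until the proposition is proved. Let $\phi^g$ be the density of $g\zeta$ and let $\phi_m^g$ be that of $e^{-s_m}g\zeta$. We omit $g$ when $g=\Id$. By uniform continuity,
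\begin{equation}\label{eq:cutoff}
\|(\chi\nu)*\phi^g_m-\chi\cdot(\nu*\phi^g_m)\|_1\to0\quad\text{for }\chi\in C_c(\R^d).
\end{equation}

\begin{lemma}\label{lem:shape}
For every finite measure $\lambda\ll\nu$ and every $g\in\GL_d(\R)$, we have $\|\lambda*\phi_m^g-\lambda*\phi_m\|_1\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:cutoff} and approximation in total variation, it suffices to treat $\lambda=\nu$. Both functions then have integral one, so the norm equals
\[2\int\E\Big(1-\frac{\tau_{x,s_m}*\phi^g}{\tau_{x,s_m}*\phi}(\zeta)\Big)_+d\nu(x).\]
The integrand is a bounded continuous function of $\tau_{x,s_m}$ that vanishes at $\Leb_{\R^d}$.
\end{proof}

For $a\in C(\mathcal H)$, let $\Op(a)$ be the Fourier multiplier on $L^2(\R^d)$ with symbol $\xi\mapsto a(\xi^\perp)$. A $C^1$ diffeomorphism $\beta$ of $\R^d$ acts unitarily by $U_\beta f=|\det D\beta\inv|^{1/2}f\circ\beta\inv$. For linear $g$, we have $U_g\inv\Op(a)U_g=\Op(a\circ g)$. The next proof uses the projection onto exact forms, a device familiar from \cite{CST}.

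\begin{lemma}\label{lem:comm}
For each $a\in C(\mathcal H)$, the norm of the commutator $[U_\beta,\Op(a)]$ tends to zero as $\delta:=\sup\|D\beta-\Id\|\to0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2(\R^d)^d$ onto the closure of the gradients of $C^1_c$ functions. It is the multiplier with symbol $\xi\xi^T/|\xi|^2$. Let $U_\beta$ act on each coordinate. By the chain rule, $U_\beta\nabla f$ is within $O(\delta)\|\nabla f\|_2$ of $\nabla(f\circ\beta\inv)$, and the same holds for $\beta\inv$. Hence $\|(1-\Pi)U_\beta^{\pm1}\Pi\|=O(\delta)$. Taking an adjoint gives $\|[U_\beta,\Pi]\|=O(\delta)$.

So the lemma holds for the symbols $\xi_i\xi_j/|\xi|^2$. The symbols for which it holds form a closed algebra, and the Stone--Weierstrass theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:full}]
For a finite measure $\lambda$, put $\psi_m(\lambda)=\sqrt{\lambda*\phi_m}$. We will repeatedly use the inequality $\|\sqrt f-\sqrt{f'}\|_2^2\le\|f-f'\|_1$.

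The unit vectors $\psi_m=\psi_m(\nu)$ tend weakly to zero. Indeed, $\nu$ is carried by open sets $O$ of arbitrarily small volume, and $\int_{O^c}\psi_m^2\to0$ for each of them. By \cite[Theorem 1.1]{tartar}, a weakly null sequence in $L^2(\R^d)$ has a subsequence for which there is a positive measure $\mathfrak m$ on $\R^d\times\mathcal H$ with
\[\langle\Op(a)\chi\psi_m,\chi\psi_m\rangle\to\int\chi^2a\,d\mathfrak m\]
for all real $\chi\in C_c(\R^d)$ and $a\in C(\mathcal H)$. Taking $a=1$ shows that $\mathfrak m$ projects to $\nu$. Let $(\kappa_x)$ be its disintegration. By \eqref{eq:cutoff} and approximation in total variation,
\begin{equation}\label{eq:H}
\langle\Op(a)\psi_m(\lambda),\psi_m(\lambda)\rangle\to\int\kappa_x(a)\,d\lambda(x)\quad\text{for all finite }\lambda\ll\nu.
\end{equation}

We show that $\kappa$ is natural. Fix a symmetry $(\gamma,E)$, a real symbol $a$ with $|a|\le1$, and $\eps>0$. Let $x_0\in E$ and $g=D_{x_0}\gamma$. Using a cutoff, we can write $\gamma=g\circ\beta$ on a small open ball $B$ around $x_0$, where $\beta$ is a diffeomorphism of $\R^d$ with $\sup\|D\beta-\Id\|$ as small as we wish. So we may arrange that, for all $x\in B$,
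\[\|[U_\beta,\Op(a\circ g)]\|\le\eps,\quad\|\phi^{D_x\gamma}-\phi^g\|_1\le\eps^2,\quad\|a\circ D_x\gamma-a\circ g\|_\infty\le\eps.\]

Let $\lambda\ll\nu|_{E\cap B}$ be a probability measure. For $x\in B$, Scheff\'e's lemma shows that the $L^1$ distance between $(g\beta)_*(\delta_x*\phi_m)$ and $\delta_{\gamma x}*\phi_m^{D_x\gamma}$ tends to zero. Integrate against $\lambda$, and apply Lemma \ref{lem:shape} to $\gamma_*\lambda\ll\nu$. We obtain
\[\limsup_m\|U_gU_\beta\psi_m(\lambda)-\psi_m(\gamma_*\lambda)\|_2\le\eps.\]
Now \eqref{eq:H} gives $\big|\int(\kappa_{\gamma x}(a)-\kappa_x(a\circ g))\,d\lambda\big|\le3\eps$. Since $\lambda$ is arbitrary,
\[|\kappa_{\gamma x}(a)-\kappa_x(a\circ D_x\gamma)|\le4\eps\]
almost everywhere on $E\cap B$. Countably many such balls cover $E$. Let $\eps\to0$, and let $a$ range over a countable dense set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
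By Propositions \ref{prop:leb} and \ref{prop:full}, every nonzero non-atomic singular measure has a natural family of finite measures on $\Gr(\R^d)$ that is not almost everywhere zero. Natural families can be normalized, and countably many can be added with weights. So there is one for which $A=\{x:\kappa_x\ne0\}$ has maximal measure. Every symmetry preserves $A$ and $A^c$ up to null sets. If $\nu(A^c)>0$, a nonzero natural family for $\nu|_{A^c}$, extended by zero, would be natural for $\nu$. This contradicts maximality.
\end{proof}

\section{Projective factors}\label{sec:factors}

We return to the action of $H$ on $X$. This section records how the absence of projective factors is used, and then verifies it in rank one. The main result is Theorem \ref{thm:criterion}.

\begin{lemma}\label{lem:density}
Let $\mu$ be ergodic and quasi-invariant with no projective factor. Let $W$ be any finite dimensional real representation of $H$, and let $f:X\to\Prob(\PP(W))$ be measurable and equivariant. Then $f(x)$ is carried by the $H$-fixed lines for a.e.\ $x$. The same holds for Grassmannians and $H$-invariant subspaces.
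\end{lemma}

\begin{proof}
The image of $H$ in $\operatorname{PGL}(W)$ has finite index in a real algebraic group. By \cite[\S3.2]{zimmer}, its orbits on $\Prob(\PP(W))$ are locally closed, and the stabilizer of a measure in $\operatorname{PGL}(W)$ is real algebraic. By ergodicity, $f$ takes values in one orbit $H/L$. By Chevalley's theorem, $L$ is the stabilizer of a line in some representation of $H$. If $L\ne H$, this line has a nonzero component in a nontrivial irreducible summand, which gives a projective factor.

So $f(x)$ is $H$-invariant. The group $H$ is generated by one-parameter subgroups that act unipotently, and their recurrent points in $\PP(W)$ are fixed. This proves the first claim. The second follows from the Pl\"ucker embedding.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $H$ be simple of real rank one with finite center. Then a nondegenerate locally finite ergodic $H$-invariant measure $\mu$ on $X$ has no projective factor.
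\end{theorem}

We use the notation of Definition \ref{def:radial}, and scale $Y$ to have curvature at most $-1$. The tool is the following form of the mass transport principle.

\begin{lemma}\label{lem:mtp}
Let $q_x:Y\to Y$ be a measurable family of partially defined maps with $q_{xh}(h\inv y)=h\inv q_x(y)$. For every compact $K$-invariant set $\Omega$ and every $r>0$,
\[\int_X\vol\big(\Omega_x\cap q_x\inv B(o,r)\big)\,d\mu(x)\le\mu(\Omega)\vol B(o,r).\]
Hence, for a.e.\ $x$, the map $q_x$ cannot send the $1$-neighbourhood of a ray ending in $\Lr(x)$ into a bounded set.
\end{lemma}

\begin{proof}
Since $q_x(ho)=hq_{xh}(o)$, the left side is the measure of
\[\{(x,h):xh\in\Omega,\ d(q_{xh}(o),h\inv o)\le r\}.\]
Substitute $x'=xh$, and use the invariance of $\mu$ and the unimodularity of $H$. For the last claim, note that such a neighbourhood meets $\Omega_x$ in a set of infinite volume once $\Omega$ is large enough.
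\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that there is a projective factor. By ergodicity it takes values in one orbit $H/L$, with $L$ proper and algebraic. If $L$ has a nontrivial unipotent radical, it fixes a point of $\partial Y$. Otherwise $L$ is reductive, hence stable under a Cartan involution \cite{mostow}, and it preserves a proper totally geodesic subspace, possibly a point. So we have an equivariant family either of proper totally geodesic subspaces $Y_x$ or of points $\xi(x)\in\partial Y$.

In the first case, let $q_x$ be the nearest point projection to $Y_x$. It is bounded on the $1$-neighbourhood of any ray that does not end in $\partial Y_x$. Lemma \ref{lem:mtp} gives $\Lr(x)\subseteq\partial Y_x$, contrary to nondegeneracy.

In the second case, we show that $\Lr(x)$ has at most one point other than $\xi(x)$, which is again a contradiction. Fix a compact $K$-invariant set $\Omega$. Let $\mathcal F_x$ be the set of geodesics $c$ with $c(+\infty)=\xi(x)$ that meet $\Omega_x$ at times tending to $-\infty$, topologized by their backward endpoints. It suffices to show that $|\mathcal F_x|\le1$ almost everywhere. Write $c_y$ for the unit speed ray from $y$ to $\xi(x)$.

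\medskip
\textbf{Claim:} For a.e.\ $x$, every element of $\mathcal F_x$ is isolated.

\begin{proof}[Proof of claim]
If $d(y,y')\le1$, the rays $c_y$ and $c_{y'}$ stay within distance one, and they converge exponentially after a time shift of at most one. So there is a constant $C$ such that, for all $t\ge0$ and all $1$-Lipschitz $f:Y\to[0,1]$,
\begin{equation}\label{eq:clock}
\Big|\int_0^tf\circ c_y-\int_0^tf\circ c_{y'}\Big|\le C.
\end{equation}
Put $r=C+3$, and let $f_x(y)$ be $r+2-d(y,\Omega_x)$, truncated to $[0,1]$. Choose $\Omega'$ so that each $\Omega'_x$ contains the $1$-neighbourhood of $\supp f_x$. Define $q^T_x(y)=c_y(t)$, where $t$ is the first time, if there is one, at which $\int_0^tf_x\circ c_y=T$.

Suppose that $B(o,1)$ meets $\Omega_x$, so that $f_x=1$ on $B(o,r)$. Let $c\in\mathcal F_x$ with $c(0)\in B(o,1)$, and let $T>r$. There is a least $t$ with $\int_{-t}^0f_x\circ c=T$. Then $t\ge T$ and $B(c(-t),1)\subseteq\Omega'_x$. For $y$ in this ball, \eqref{eq:clock} shows that the time defining $q_x^T(y)$ is within $C+1$ of $t$. So $q^T_x(y)\in B(o,r)$.

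For finitely many distinct geodesics $c$, these balls are disjoint when $T$ is large. By Lemma \ref{lem:mtp} and Fatou's lemma, for almost every such $x$ only finitely many elements of $\mathcal F_x$ meet $B(o,1)$. By invariance, for a.e.\ $x$ the same holds for all the balls $B(ho,1)$ that meet $\Omega_x$, with $h$ in a countable dense subset of $H$. Each element of $\mathcal F_x$ passes through the interior of one of these balls, so it is isolated.
\end{proof}

Now define $q_x(y)=c_y(t)$, where $t$ is the infimum of the times $t\ge0$ at which $B(c_y(t),2)$ meets two elements of $\mathcal F_x$. Suppose that $c,c'\in\mathcal F_x$ are distinct. By the claim, there is $t_0$ such that no other element of $\mathcal F_x$ comes within distance $3$ of the ray $c((-\infty,t_0])$. There is also $t_1>t_0$ with $d(c(t_1),c')\le1$. So $q_x$ maps the $1$-neighbourhood of this ray into the $1$-neighbourhood of $c([t_0,t_1])$. By Lemma \ref{lem:mtp}, this happens only for a null set of $x$.
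\end{proof}

\section{Measure classification and joinings}\label{sec:joinings}

We now combine the two preceding sections.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lift $\mu$ to a $\Gamma$-invariant measure $\tilde\mu$ on $G$. Let $\nu$ be the image on $Z=G/H$ of an equivalent probability measure. It is quasi-invariant and ergodic under $\Gamma$. By Fubini's theorem, a Borel set $A\subseteq G$ is $\tilde\mu$-null exactly when $\{h:gh\in A\}$ is Haar null for $\nu$-a.e.\ $gH$.

By ergodicity, $\nu$ is purely atomic, absolutely continuous, or non-atomic and singular. The first two cases give the two alternatives in the theorem. In the third case, Theorem \ref{thm:singular} applies, since $\dim Z\ge2$. The resulting family $\kappa$ is $\Gamma$-equivariant on an invariant conull set. So
\[f(\Gamma g)=(D_{H}g)\inv_*\kappa_{gH}\]
defines an $H$-equivariant map $X\to\Prob(\Gr(\mathfrak g/\mathfrak h))$, where $D_Hg$ is the derivative of $g$ at the base point of $Z$. This contradicts Lemma \ref{lem:density} and irreducibility.

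Now let $\mu$ be locally finite and invariant. Then $\tilde\mu$ is the integral of the Haar measures on the cosets $gH$ against a locally finite $\Gamma$-invariant measure on $Z$. If this measure is atomic, its atoms have equal mass. They form a closed discrete orbit, and so the corresponding $H$-orbit is closed. In the absolutely continuous case, note that $\mathfrak g$ is perfect, so Haar measure on $X$ is $H$-invariant. The density of $\mu$ is then $H$-invariant, hence $\mu$-a.e.\ constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joinings}]
Here $\mathfrak g/\mathfrak h$ is the adjoint representation of $G_0$, which is irreducible. So Theorems \ref{thm:criterion} and \ref{thm:main} apply. If the stabilizer of the closed orbit were not Zariski dense, Chevalley's theorem would give a projective factor, as in Lemma \ref{lem:density}.
\end{proof}

\section{Geodesic planes of arbitrary dimension}\label{sec:planes}

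This section is devoted to Theorem \ref{thm:planes}. If $\nu$ has an atom, we take $R$ to be that atom. So assume that $\nu$ has no atoms. We first use the scenery to attach a larger plane $R(S)$ to almost every $S$. We then show that $\nu$ is absolutely continuous on the fibers of $S\mapsto R(S)$, and finally that $R(S)$ lies in a single $\Gamma$-orbit.

\subsection{The sceneries are flat}

We view a $k$-plane $S$ as a subspace of signature $(k,1)$ in $\R^{n,1}$. Orthogonal complements and adjoints refer to the Lorentz form, and norms to the standard Euclidean structure. Then
\[T_S\cC_k=\Hom(S,S^\perp)\subset\operatorname{End}(\R^{n,1}),\]
and $G=\SO(n,1)^\circ$ acts on these spaces by conjugation. For small $w\in\Hom(S,S^\perp)$, let $S[w]\in\cC_k$ be the graph of $w$. Let $H_S\cong\SO(k,1)^\circ$ be the identity component of the group fixing $S^\perp$ pointwise. The $H_S$-invariant subspaces of $T_S\cC_k$ are the spaces $\Hom(S,F)$ with $F\subseteq S^\perp$.

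Fix a base plane, and let $H$ be its group. The measure $\nu$ corresponds to a nondegenerate locally finite $H$-invariant measure on $X$. Applying Theorem \ref{thm:criterion} and Lemma \ref{lem:density} to its ergodic components gives the following.
\begin{itemize}
\item[$(*)$] Let $(\kappa_S)$ be a $\Gamma$-equivariant family of probability measures on a Grassmannian of a finite dimensional representation of $G$. Then, for $\nu$-a.e.\ $S$, the measure $\kappa_S$ is carried by $H_S$-invariant subspaces.
\end{itemize}

Fix a scenery $(P_S)$ of $\nu$, along a sequence $(T_m)$.

\begin{lemma}\label{lem:planeflat}
For a.e.\ $S$, $P_S$ is carried by the measures $\Leb_{\Hom(S,F)}$ with $0\ne F\subseteq S^\perp$.
\end{lemma}

\begin{proof}
A point of the hyperbolic plane $S$ determines a Euclidean structure on the vector space $S$, and so a Hilbert--Schmidt form on $\Hom(S,S^\perp)$. This equivariantly identifies the hyperbolic plane with a totally geodesic submanifold $Y_S$ of the space of forms up to scale.

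By $(*)$, there is no equivariant family of probability measures on $\partial S\subset\PP(S)$. So by Lemma \ref{lem:flow}, $\Phi_S|_{Y_S}$ has a nonempty convex set $C_S$ of minima. By $(*)$ again, the points of $C_S$ span $S$, so $C_S$ has interior in $Y_S$. The algebra $\cA(C_S)$ contains the logarithms of the endomorphisms $Q\inv Q'$, and these generate the Lie algebra of $H_S$. That Lie algebra is perfect, so it lies in $\cJ(C_S)$. Since $H_S$ fixes no nonzero vector of $\Hom(S,S^\perp)$, Lemma \ref{lem:flat} shows that $P_S$ is carried by flat measures. Their subspaces are $H_S$-invariant by $(*)$, and nonzero by Lemma \ref{lem:zero} and $(*)$.
\end{proof}

Let $R(S)$ be the smallest plane that contains $S$ and $P_S$-almost every $F$. The map $S\mapsto R(S)$ is measurable and equivariant. By ergodicity it takes values in $\cC_r$ for a fixed $r>k$.

\subsection{An expanding Markov chain}

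Let $\Sigma\subset\Gamma$ be a finite symmetric set containing $1$, and let $\theta:\cC_k\to[0,1]$ be Lipschitz with compact support. Put
\[p_\gamma(S)=\frac{\theta(S)\theta(\gamma S)}{|\Sigma|}\quad\text{for }\gamma\in\Sigma-\{1\},\qquad p_1=1-\sum_{\gamma\ne1}p_\gamma.\]
Consider the Markov chain $S_{i+1}=\gamma_{i+1}S_i$, in which $\gamma_{i+1}=\gamma$ with probability $p_\gamma(S_i)$. Since $p_\gamma(S)=p_{\gamma\inv}(\gamma S)$, the normalized restriction of $\nu$ to $\supp\theta$ is stationary. We use it as the law of $S_0$. Put
\[g_j=\gamma_j\cdots\gamma_1,\qquad\lambda=\lim_{j\to\infty}\frac1j\log\|g_j\|,\qquad\Delta_j=\sum_{0\le i<j}\frac{\|g_i\|}{\|g_j\|\,p_{\gamma_{i+1}}(S_i)}.\]

\begin{lemma}\label{lem:chain}
We can choose $\Sigma$ and $\theta$ so that $\lambda>0$ with positive probability. On this event, the random variables $\Delta_j$ are tight.
\end{lemma}

\begin{proof}
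We use Ledrappier's form of Furstenberg's criterion \cite{ledrappier}. For a bounded invertible linear cocycle determined by the transitions of a stationary Markov chain, it states that if the extremal exponents are almost surely equal, then there are probability measures on the projective fibers, depending only on the state, that are equivariant under almost every transition.

Suppose that $\lambda=0$ almost surely for all choices. The criterion gives $\kappa_S\in\Prob(\PP(S))$ with $\kappa_{\gamma S}=\gamma\kappa_S$ for a.e.\ $S$ such that $p_\gamma(S)>0$. Let $\Sigma$ exhaust $\Gamma$ and let $\{\theta>0\}$ exhaust $\cC_k$. A limit of these families, taken as in Lemma \ref{lem:limit}, contradicts $(*)$.

Extend the chain to all integer times. When $\lambda>0$, the top exponent is simple, since the singular values of $g\in G$ are $\|g\|,1,\ldots,1,\|g\|\inv$. Let $a_j$, $j\in\mathbb Z$, be the logarithmic expansion along the top Oseledets line. Then $e^{a_j}\le\|g_j\|\le Ce^{a_j}$ for $j\ge0$, with a finite random constant $C$. Hence
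\[\Delta_j\le C\sum_{-\infty<i<j}\frac{e^{a_i-a_j}}{p_{\gamma_{i+1}}(S_i)}.\]
These sums form a stationary sequence. They are finite, because $a_i/i\to\lambda$ as $i\to-\infty$ and $\E[1/p_{\gamma_1}(S_0)]\le|\Sigma|$.
\end{proof}

\subsection{The fiber measures are absolutely continuous}

We will use the following consequence of two theorems of Alberti--Marchese and De Philippis--Rindler.

\begin{theorem}[\cite{AM,DPR}]\label{thm:dpr}
Suppose that a finite measure on $\R^\ell$ is an integral of measures that are absolutely continuous with respect to length on $C^1$ arcs. Suppose that at almost every point, the conditional law of the tangent line is not carried by a proper subspace. Then the measure is absolutely continuous.
\end{theorem}

Indeed, the decomposability bundle of such a measure is $\R^\ell$. So every Lipschitz function is differentiable almost everywhere by \cite[Theorem 1.1]{AM}, and this implies absolute continuity by \cite[Theorem 1.14]{DPR}.

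\begin{proposition}\label{prop:fibers}
Disintegrate a probability measure equivalent to $\nu$ over the map $S\mapsto R(S)$. Then the fiber measure over almost every $R$ is absolutely continuous with respect to $m_R$.
\end{proposition}

\begin{proof}
By a \emph{family of arcs} we mean a random $C^1$ arc in a random set $\cC_k(R)$, together with a random point $S$ on it, subject to three conditions. Given the arc and $R$, the law of $S$ is absolutely continuous with respect to length. The unconditional law of $S$ is absolutely continuous with respect to $\nu$. Finally, $R(S)=R$ almost surely. The \emph{span} of the family at $S$ is the smallest subspace that carries the conditional law of the tangent line given $S$. It is taken to be zero where the density of the law of $S$ vanishes.

By mixing countably many families, we obtain one whose span contains that of every other family almost everywhere. This maximal span is $\Gamma$-equivariant. By $(*)$, it equals $T_S\cC_k(R'(S))$ for an equivariant family of planes $S\subseteq R'(S)\subseteq R(S)$. If $R'=R$ almost everywhere, we condition on $R$ and apply Theorem \ref{thm:dpr}. So suppose not. By ergodicity and the definition of $R(S)$,
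\begin{equation}\label{eq:outside}
P_S\{F\not\subseteq R'(S)\}>0\quad\text{for a.e.\ }S.
\end{equation}
We will construct a family of arcs that contradicts maximality.

\medskip
\emph{Step 1: stopping the chain.} Choose a compact set $B\subseteq\supp\theta$ inside a chart, and $\lambda_0>0$, such that the event $\cG=\{S_0\in B,\ \lambda>2\lambda_0\}$ has positive probability. Write $S=S_0$. Choose $s$ uniformly in $[0,T_m]$, independently of the chain, and let $\tau=\tau_{S,s}$, computed from $\nu|_B$ in the chart. Let $j=j(s)$ be the first time at which $\|g_j\|\ge e^s$. Since $\Sigma$ is finite, $\|g_j\|=O(e^s)$, and each value of $j$ is taken on an interval of $s$ of bounded length. Put
\[\cG_m=\cG\cap\{j(s)\le T_m/\lambda_0\}\cap\{\Delta_{j(s)}\le D\}.\]
Then
\[\Pr(\cG-\cG_m)\le o(1)+\frac{O(1)}{T_m}\sum_{j\le T_m/\lambda_0}\Pr(\cG,\ \Delta_j>D),\]
which is as small as we wish for large $D$, by Lemma \ref{lem:chain}. On $\cG$, the law of $(S,\tau)$ converges to a law under which $\tau$ has distribution $P_S$ given $S$. So by \eqref{eq:outside} we can fix $D$ with the following property: in every limit of the laws on $\cG_m$, we have $\tau=\Leb_{\Hom(S,F)}$ with $F\subseteq R(S)$, and $F\not\subseteq R'(S)$ with positive probability.

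\medskip
\emph{Step 2: following a nearby plane.} Given $S$ and $s$, choose $\tilde S$ independently of the chain, according to the normalized restriction of $\nu|_B$ to $B(S,\eps e^{-s})$. Write $\tilde S=S[e^{-s}w]$, so that $\|w\|=O(\eps)$. Then
\[g_i\tilde S=S_i[e^{-s}g_iwg_i\inv].\]
The planes $S_i$ stay in a compact set, and $g_i$ maps $S^\perp$ isometrically onto $S_i^\perp$. Hence $d(g_i\tilde S,S_i)=O(\eps\|g_i\|/\|g_j\|)$ for $i\le j$. The functions $p_\gamma$ are Lipschitz, so on $\cG_m$,
\[\prod_{i<j}\frac{p_{\gamma_{i+1}}(g_i\tilde S)}{p_{\gamma_{i+1}}(S_i)}\ge1-O(\eps D)\ge\frac12,\]
once $\eps$ is fixed small enough. That is, the word $\gamma_1,\ldots,\gamma_j$ is at least half as likely for the chain started at $\tilde S$ as for the chain started at $S$.

Put $S'=g_jS$ and $\tilde S'=g_j\tilde S$. By Lemma \ref{lem:basic}, the law of $\tilde S$ given $s$ is at most a constant times $\nu|_B$. So for every Borel set $A$, stationarity gives
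\begin{align*}
\Pr(\cG_m,\ \tilde S'\in A)&\le O(1)\Pr\big(j(s)\le T_m/\lambda_0,\ S_{j(s)}\in A\big)\\
&\le\frac{O(1)}{T_m}\sum_{j\le T_m/\lambda_0}\Pr(S_j\in A)=O(\nu(A)).
\end{align*}
The same bound holds for $S$, $\tilde S$ and $S'$.

\medskip
\emph{Step 3: passing to the limit.} Put $\iota=g_j|_{S^\perp}$ and $\pi=e^{-s}g_j|_S$. Then
\[\tilde S'=S'[\iota w\pi^*],\]
and $\|\pi\|$ is bounded above and below for large $s$. Condition on $\cG_m$, and pass to a limit in law of $(S,\tau,S',\iota,\pi,w)$, together with the values of $R$ and $R'$ at $S,\tilde S,S',\tilde S'$. We keep the same letters for the limits, and now $\tilde S=S$. By Step 2 and Lusin's theorem, the limiting values of $R$ and $R'$ are their values at the limiting planes, and the law of $\tilde S'$ is absolutely continuous with respect to $\nu$. The event $\cG_m$ did not involve $\tilde S$. So, given $(S,F,S',\iota,\pi)$, the limit $w$ is uniformly distributed on a solid ellipsoid in $\Hom(S,F)$.

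Before the limit, $\tilde S^\perp$ consists of the vectors $u-e^{-s}w^*u$ with $u\in S^\perp$, and $g_j$ sends such a vector to $\iota u-\pi w^*u$. By equivariance, for $\hat R\in\{R,R'\}$ we have in the limit
\begin{equation}\label{eq:parallel}
\hat R(\tilde S')^\perp=\{\iota u-\pi w^*u:u\in\hat R(S)^\perp\},\qquad\hat R(S')^\perp=\iota\big(\hat R(S)^\perp\big).
\end{equation}
If $u\perp R(S)$, then $u\perp F$ and $w^*u=0$. So $R(\tilde S')=R(S')$.

Choose a Gaussian vector $w_1\in\Hom(S,F)$, conditionally independent of the other variables. Almost surely $w_1\pi^*\ne0$. Slicing the ellipsoid by lines parallel to $w_1$, we see that the arcs
\[t\mapsto S'[\iota(w+tw_1)\pi^*],\]
with the point $\tilde S'$, form a family of arcs in $\cC_k(R(S'))$. By maximality, they are tangent at $\tilde S'$ to $\cC_k(R'(\tilde S'))$. This says that the image of $\iota w_1\pi^*$ lies in $R'(\tilde S')$. As this holds for almost every $w_1$, we get $\iota F\subseteq R'(\tilde S')$.

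Finally, $\pi w^*u\in S'$ is orthogonal to $\iota F$. So \eqref{eq:parallel} shows that $F$ is orthogonal to $R'(S)^\perp$. Thus $F\subseteq R'(S)$ almost surely, which contradicts Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{thm:planes}}

Let $\bar\nu$ be the image of the measure class of $\nu$ under $S\mapsto R(S)$. It suffices to show that $\bar\nu$ has an atom $R$. In that case, ergodicity and Proposition \ref{prop:fibers} show that $\nu$ is absolutely continuous with respect to the sum of the distinct $\Gamma$-translates of $m_R$. Its density is $\Gamma$-invariant, hence $\nu$-a.e.\ constant.

Suppose then that $\bar\nu$ has no atoms, so that $r<n$. Let $\ell=\dim\cC_k(R)$ for $R\in\cC_r$. By Proposition \ref{prop:fibers}, there is a probability measure
\[\nu_1=\int\lambda_R\,d\nu'(R)\ll\nu,\]
where $\nu'\ll\bar\nu$ is its image, both are compactly supported in charts, and the probability measures $\lambda_R$ satisfy $\lambda_R\le Cm_R$.

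The functions $\log\big(\nu_1(B(S,e^{-s}))/\nu_1(B(S,e^{-s-1}))\big)$ are uniformly integrable, by Lemma \ref{lem:basic}. As a function of $\tau_{S,s}$, this expression is continuous at each flat measure $\Leb_V$, where it equals $\dim V$. By Lemma \ref{lem:planeflat}, $\dim V\le\ell$ in the scenery. Averaging over $s\in[0,T_m]$ and telescoping, we obtain for $\rho=e^{-T_m}$
\begin{equation}\label{eq:upper}
-\int\log\nu_1(B(S,\rho))\,d\nu_1(S)\le(\ell+o(1))T_m.
\end{equation}

On the other hand,
\[\nu_1(B(S,\rho))\le C\rho^\ell\,\nu'\{R_1:d(S,\cC_k(R_1))\le\rho\}.\]
If $d(R,R_1)\ge\sqrt\rho$, there is a unit linear functional that vanishes on $R_1$ and has norm at least $c\sqrt\rho$ on $R$. So the planes $S\subset R$ with $d(S,\cC_k(R_1))\le\rho$ all lie within $O(\sqrt\rho)$ of one hyperplane of $R$. They have $\lambda_R$-measure $O(\sqrt\rho)$. By Jensen's inequality on each fiber, the left side of \eqref{eq:upper} is at least
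\[\ell\,T_m-\int\log\big(\nu'(B(R,\sqrt\rho))+C\sqrt\rho\big)\,d\nu'(R)-O(1).\]
Therefore $-\log\nu'(B(R,e^{-T_m/2}))=o(T_m)$ in $\nu'$-measure.

Telescoping again, we find that for each $A>1$ the ratio
\[\nu'(B(R,Ae^{-s}))\big/\nu'(B(R,e^{-s}/A))\]
tends to $1$ in probability, when $s$ is uniform in $[0,T_m/2]$. So any scenery of $\bar\nu$ along a subsequence of $(T_m/2)$ is the point mass at $\delta_0$ for $\nu'$-a.e.\ $R$. By ergodicity, this holds for $\bar\nu$-a.e.\ $R$.

Lemma \ref{lem:zero} now gives an equivariant family of probability measures $\kappa_R$ on $\PP(\Hom(R,R^\perp))$. By $(*)$, $\kappa_{R(S)}$ is carried by maps that are fixed by $H_S$, that is, by maps that vanish on $S$. By Proposition \ref{prop:fibers}, for almost every $R$ this holds for a set of $S\in\cC_k(R)$ of positive $m_R$-measure. Finitely many of these planes span $R$, and no nonzero map vanishes on all of them. This contradiction completes the proof. \qed

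\end{document}
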